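\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[totalwidth=15cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\AdS}{\mathbb{A}\mathrm{d}\mathbb{S}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\BV}{BV_{\mathrm{loc}}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\QF}{\mathcal{QF}_{AdS}(S)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Convex surfaces with prescribed CAT$(-1)$ metrics]
{Convex surfaces with prescribed CAT$(-1)$ metrics in anti-de Sitter spacetimes}
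\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a closed surface of genus at least $2$, with a hyperbolic metric $h_0$ and an arbitrary metric $d$ of curvature at most $-1$ in the sense of Alexandrov. We prove that $d$ is induced on a past-convex Cauchy surface in exactly one quasifuchsian AdS spacetime with left metric $h_0$. This follows from a classification of complete convex spacelike surfaces in $\AdS^3$, with no assumption of regularity or symmetry: the past-convex isometric immersions of a $\CAT(-1)$ plane are parametrized, up to right translation, by the strictly monotone maps from its ideal boundary to the circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Throughout, $S$ is a closed oriented surface of genus at least $2$ and $\cT_S$ is its Teichm\"uller space. We write $\QF$ for the space of quasifuchsian anti-de Sitter (AdS) spacetimes marked by $S$. These are the maximal globally hyperbolic AdS $3$-manifolds whose Cauchy surfaces are identified with $S$ up to isotopy. By the work of Mess \cite{mess}, such a spacetime is determined by its holonomy, a pair $(\rho_L,\rho_R)$ of Fuchsian representations. The corresponding points of $\cT_S$ are its left and right metrics.

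\begin{theorem}\label{thm:closed}
Let $d$ be a locally $\CAT(-1)$ length metric on $S$, and let $h_0\in\cT_S$. There is exactly one $M\in\QF$ with left metric $h_0$ in which $(S,d)$ embeds isometrically, compatibly with the marking, as a past-convex Cauchy surface. The embedding is also unique.
\end{theorem}

For smooth metrics of curvature $K<-1$ and smooth surfaces, existence is due to Tamburelli \cite{tam} and uniqueness to Chen and Schlenker \cite{CS}. For hyperbolic cone-metrics with angles larger than $2\pi$, Prosanov \cite{pro} proved existence. He proved uniqueness among bent surfaces when the metric is sufficiently small, and conjectured it in general. Theorem \ref{thm:closed} contains these statements and proves the conjectured uniqueness. Its curvature hypothesis cannot be weakened, since the metric of a convex spacelike surface is locally a limit of smooth metrics with $K\leq-1$ (see Lemma \ref{lm:liberman}).

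We deduce Theorem \ref{thm:closed} from a statement in which no group acts. A \emph{$\CAT(-1)$ plane} is a complete $\CAT(-1)$ space $X$ homeomorphic to $\R^2$. Its ideal boundary $\partial X$ is a circle. If $X$ is oriented, we call a map $\phi:\partial X\to\partial\HH^2$ \emph{admissible} if it is injective, preserves the cyclic order, and agrees at each point $\theta$ with its one-sided limit $\phi(\theta^-)$. The last condition only fixes the values of $\phi$ at its jumps. Every orientation-preserving homeomorphism is admissible.

Identify $\AdS^3$ with $G=\PSL(2,\R)$ and fix $o\in\HH^2$. The \emph{left boundary map} of a past-convex isometric immersion $\sigma:X\to\AdS^3$ is defined by
\[ \phi_\sigma(\theta)=\lim_{t\to\infty}\sigma(\gamma(t))\cdot o~, \]
where $\gamma$ is any geodesic ray of $X$ ending at $\theta$.

\begin{theorem}\label{thm:plane}
Let $X$ be a $\CAT(-1)$ plane.
\begin{enumerate}[(1)]
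\item Every past-convex isometric immersion $\sigma:X\to\AdS^3$ is a proper embedding. The map $\phi_\sigma$ is well defined, and is admissible for one of the two orientations of $X$.
\item For either orientation and every admissible map $\phi$, there is a past-convex isometric immersion $\sigma$ with $\phi_\sigma=\phi$. It is unique up to right multiplication by an element of $G$.
\end{enumerate}
\end{theorem}

There is no lower bound on the curvature of $X$ and no bound on the principal curvatures of $\sigma$. The map $\phi$ need not be quasisymmetric, or even continuous. Applying $g\mapsto g^{-1}$, or conjugating by a matrix of determinant $-1$, gives the corresponding statements for right instead of left data and for future-convex surfaces.

\subsection{Background and motivations}

The model for these results is the classical theory of convex surfaces in $\R^3$. Alexandrov realized every metric of non-negative curvature on the sphere by a convex surface, and Pogorelov proved uniqueness without any smoothness assumption, see \cite{pog}. Existence can be obtained by approximation, but uniqueness does not pass to limits. In the AdS setting, Labeni \cite{lab} realized every locally $\CAT(-1)$ metric on $S$ in a Fuchsian spacetime.

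A second source is Thurston's Earthquake Theorem \cite{thu}. Through the relation between earthquakes and pleated surfaces found by Mess \cite{mess} (see also \cite{DS}), it corresponds to the case of Theorem \ref{thm:plane} where $X=\HH^2$ and $\phi$ is a homeomorphism. Metrics of constant curvature $K<-1$ correspond in the same way to landslides. These were introduced on closed surfaces by Bonsante, Mondello and Schlenker \cite{BMS}, and studied for quasisymmetric boundary data by Bonsante and Seppi \cite{BS18}. Theorem \ref{thm:plane} can thus be read as an earthquake theorem whose source is an arbitrary $\CAT(-1)$ plane.

Two neighbouring problems have recently been treated for smooth metrics. Schlenker \cite{sch} proved an analog of the theorem of \cite{CS} for hyperbolic ends. Prosanov, Schlenker and Smith \cite{PSS} proved uniqueness when the metrics on two oppositely convex Cauchy surfaces are prescribed. We do not consider the non-smooth versions of those problems.

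\subsection{Outline of the paper}

Section \ref{sec:prelim} sets up the notation and constructs the left boundary map. Section \ref{sec:proof} proves the two theorems, and Section \ref{sec:appl} lists some consequences.

Uniqueness is proved by comparing two immersions directly, without a deformation argument. Their left frames (a notion going back to \cite{mess,KS}) differ by a map $N:X\to\SL(2,\R)$, a variant of the classical rotation field of two isometric surfaces. The trace of $N$ plays the role of the function $\mu$ to which Chen and Schlenker apply the maximum principle. We control it by an integral formula, in the tradition of Blaschke and Herglotz. The point is that our formula is \emph{linear} in the two second fundamental forms, so it still makes sense when they are measures. Existence is reduced to Tamburelli's theorem by means of reflection groups.

\section{Preliminaries}\label{sec:prelim}

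\subsection{The 3-dimensional anti-de Sitter geometry}

We use the matrix model, see \cite{BS20}. Let $\langle\cdot,\cdot\rangle$ be the polarization of $-\det$ on $M_2(\R)$. It induces the AdS metric on $\SL(2,\R)$ and on $G$, and $(a,b)\in G\times G$ acts by $g\mapsto agb^{-1}$. Maps to $G$ from simply connected spaces are lifted to $\SL(2,\R)$ when convenient. On $\mathfrak g=\mathfrak{sl}(2,\R)$ we have
\[ \langle\xi,\zeta\rangle=\tfrac12\tr(\xi\zeta)~,\qquad \xi\zeta+\zeta\xi=2\langle\xi,\zeta\rangle~. \]
We identify $\HH^2$ with the future sheet of $\{p\in\mathfrak g : p^2=-1\}$, and $\partial\HH^2$ with the set of future null rays. The group $G$ acts on both by conjugation.

Let $\xi\in\mathfrak g$ be a unit spacelike vector. The flow $\exp(t\xi)$ has an attracting fixed point $\xi^+$ and a repelling fixed point $\xi^-$ in $\partial\HH^2$. They are the endpoints of the arc
\[ A(\xi)=\{[\ell]\in\partial\HH^2 : \langle\xi,\ell\rangle\leq0\}~. \]
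We write $[a,b]$ for the positively oriented arc from $a$ to $b$, and we orient $\partial\HH^2$, hence $\HH^2$, so that $A(\xi)=[\xi^+,\xi^-]$. As a vector field on the circle, $\xi$ is then negative in the interior of $A(\xi)$ and positive outside $A(\xi)$. The arc $A(-\xi)$ is the closure of the complement of $A(\xi)$.

\subsection{Convex surfaces and CAT$(-1)$ planes}

We refer to \cite{BH} for $\CAT(-1)$ spaces. Metrics on surfaces are assumed to induce the given topology. We will use the following result of Chowdhury, Hu, Romney and Tsou (see also \cite{lab} for closed surfaces).

\begin{theorem}[{\cite[Theorem 1.4]{CHRT}}]\label{thm:smooth}
Every locally $\CAT(-1)$ length metric on a surface without boundary is a uniform limit of distances of smooth Riemannian metrics with $K\leq-1$.
\end{theorem}

In particular, a $\CAT(-1)$ plane $X$ has the same compactification as a smooth one, so $\overline X=X\cup\partial X$ is a closed disk.

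Consider a box $D\times(-r,r)\subset\AdS^3$ in an affine chart of $\mathbb P(M_2(\R))$, where $D$ is a disk and the upward vertical direction is future timelike. A \emph{patch} is the graph in such a box of a concave function whose support planes are all spacelike. It carries the length metric defined by the Lorentzian lengths of Lipschitz paths. A \emph{past-convex isometric immersion} is a map which is a local isometry onto open subsets of patches.

The condition on support planes is automatic for a convex Cauchy surface. Indeed, a non-spacelike support plane at $x$ contains a past-directed causal segment from $x$, and the points of the graph below this segment would be in the causal past of $x$.

If $n$ is the future unit normal of a support plane of $\sigma$ at $x$, then
\begin{equation}\label{eq:support}
\langle n,\sigma(x)\rangle=0~,\qquad\langle n,\sigma(y)\rangle\geq0\quad\text{for $y$ in the same patch.}
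\end{equation}
Limits of support planes are support planes, so these normals are locally bounded.

\begin{lemma}\label{lm:Pi}
Let $\sigma$ be a past-convex isometric immersion of a $\CAT(-1)$ plane $(X,d)$. Then $\Pi(x)=\sigma(x)\cdot o$ defines a locally bi-Lipschitz homeomorphism $X\to\HH^2$, and $d_{\HH^2}(\Pi(x),\Pi(y))\geq2d(x,y)$. In particular $\sigma$ is a proper embedding.
\end{lemma}

\begin{proof}
The differential of $g\mapsto q=g\cdot o$ sends $\xi g$ to $[\xi,q]$, whose squared norm is $4\langle\xi,\xi\rangle+4\langle\xi,q\rangle^2$. So it expands spacelike vectors by a factor at least $2$. Each chord of a patch is parallel to a support plane at an intermediate point, so short chords are uniformly spacelike. Hence $\Pi$ is locally bi-Lipschitz, and it is open by invariance of domain. It multiplies lengths by at least $2$ and $X$ is complete, so it is a covering of $\HH^2$. The lemma follows.
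\end{proof}

\subsection{Geodesics on convex surfaces}

Call a locally Lipschitz curve $c$ in $G$ \emph{monotone} if $\xi=c'c^{-1}$ is unit spacelike, and $\xi(s)-\xi(t)$ is future timelike or zero for almost all $s<t$. The functions $\langle\xi,\ell\rangle$, for $\ell$ future null, are then non-decreasing. So $\xi$ has one-sided limits everywhere and is continuous off a countable set. We write $\xi(t)$ only at points of continuity. We record two properties.
\begin{enumerate}
\item[(M1)] If $s<t$ then $A(\xi(t))\subset A(\xi(s))$. If moreover $\xi(t)\neq\xi(s)$, the first arc lies in the interior of the second.
\item[(M2)] If uniformly Lipschitz monotone curves $c_k$ converge uniformly to a monotone curve $c$, then $\xi_k(t)\to\xi(t)$ at all interior points of continuity of $\xi$.
\end{enumerate}
The second holds because $\xi_k\to\xi$ weakly, and weakly convergent monotone functions converge at the points of continuity of the limit.

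The next lemma is a version of Liberman's lemma on geodesics of convex surfaces, see \cite{pog}. Convergence results for induced metrics can also be found in \cite{lab,pro}.

\begin{lemma}\label{lm:liberman}
Let the patch $\Sigma$ be the graph of $f$, and let $\Sigma_k$ be the graphs of smooth concave functions $f_k$ converging locally uniformly to $f$. Near each point of $D$, the distances $d_k$ induced on $\Sigma_k$ converge uniformly to the distance $d$ induced on $\Sigma$. Any two nearby points of $\Sigma$ are joined by a unit speed shortest path which is a monotone curve.
\end{lemma}

\begin{proof}
Limits of tangent planes of the $\Sigma_k$ are support planes of $\Sigma$. So, locally and for large $k$, the $\Sigma_k$ are uniformly spacelike and the $d_k$ are uniformly bi-Lipschitz to the Euclidean distance of $D$. It is therefore enough to prove pointwise convergence.

Let $y(t)$ be a Lipschitz path in $D$. Wherever $y$ and $f\circ y$ are differentiable, $(f\circ y)'=q\cdot y'$ for every supergradient $q$ of $f$ at $y(t)$. Hence $(f_k\circ y)'\to(f\circ y)'$ almost everywhere, and the lengths of the lifts of $y$ converge. This gives $\limsup d_k\leq d$.

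Now fix nearby points $y_0\neq y_1$. Let $c_k:[0,1]\to\Sigma_k$ be a minimizing geodesic between them, of speed $l_k=d_k(y_0,y_1)$. By convexity, $c_k''=l_k^2c_k-\kappa_kn_k$ with $\kappa_k\geq0$, where $n_k$ is the future unit normal. So $\xi_k=c_k'c_k^{-1}$ satisfies
\[ \xi_k'=c_k''c_k^{-1}-\xi_k^2=-\kappa_k\,n_kc_k^{-1}~. \]
The vectors $n_kc_k^{-1}$ stay in a compact subset of $\HH^2$. Thus, for $s<t$, the vector $\xi_k(s)-\xi_k(t)$ lies in a fixed closed convex cone whose non-zero elements are future timelike. The $\xi_k$ are bounded, so by Helly's theorem every subsequence has a pointwise convergent subsequence. The limit curve lies in $\Sigma$ and has constant speed $\lim l_k\leq d(y_0,y_1)$. So equality holds, the limit is a shortest path, and its unit speed parametrization is monotone.
\end{proof}

Every concave function can be smoothed by convolution, and geodesics in $X$ are unique. Therefore \emph{$\sigma\circ\gamma$ is monotone for every unit speed geodesic $\gamma$ of $X$}. We set $\xi_\gamma=(\sigma\circ\gamma)'(\sigma\circ\gamma)^{-1}$.

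\subsection{The left boundary map}

For an admissible map $\phi$ we set
\begin{equation}\label{eq:C}
C_\phi(\theta)=[\phi(\theta),\phi(\theta^+)]=\bigcap_{\eta\neq\theta}[\phi(\theta),\phi(\eta)]~.
\end{equation}
These arcs partition $\partial\HH^2$, and all but countably many are points.

\begin{proposition}\label{prop:boundary}
Let $\sigma$ be a past-convex isometric immersion of a $\CAT(-1)$ plane $X$, and orient $X$ so that $\Pi$ preserves orientation. Then $\phi=\phi_\sigma$ is well defined and admissible. If $\gamma$ is a ray ending at $\theta$, then for all $t$,
\begin{equation}\label{eq:ray}
C_\phi(\theta)\subset A(\xi_\gamma(t))~,\qquad\phi(\theta)\neq\xi_\gamma^-(t)~.
\end{equation}
If $\gamma$ is a complete geodesic from $\eta$ to $\theta$, then
\begin{equation}\label{eq:line}
\bigcap_tA(\xi_\gamma(t))\subset[\phi(\theta),\phi(\eta)]~.
\end{equation}
\end{proposition}

\begin{proof}
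Let $\gamma$ be a ray ending at $\theta$. By (M1), $\bigcap_tA(\xi_\gamma(t))$ is a closed arc, possibly a point, with initial point $e(\gamma)=\lim\xi_\gamma^+(t)$. Moreover $e(\gamma)\neq\xi_\gamma^-(t)$ for all $t$. Let $C\subset\partial\HH^2$ be the set of limits of sequences $\Pi(x_k)$ with $x_k\to\theta$. It is closed and connected, because $\overline X$ is a disk. We claim that
\begin{equation}\label{eq:cluster}
\lim_{t\to\infty}\Pi(\gamma(t))=e(\gamma)~,\qquad C\subset\bigcap_tA(\xi_\gamma(t))~.
\end{equation}

Consider a monotone curve $c$ on $[t,T]$, and a short arc $[a,\xi^+(t)]$ with $a\notin A(\xi(t))$. For $s\in[t,T]$, the vector field $\xi(s)$ is positive at $a$ and non-positive at $\xi^+(T)$. The flow of this time-dependent field is $c(s)c(t)^{-1}$, so
\begin{equation}\label{eq:flow}
c(T)\big(c(t)^{-1}[a,\xi^+(t)]\big)\subset[a,\xi^+(T)]\subset[a,\xi^-(t)]~.
\end{equation}
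Recall also that if $g_k\cdot o\to\alpha\in\partial\HH^2$, then a subsequence of $g_k$ converges to $\alpha$ on the complement of one point of the circle.

Applied to $c=\sigma\circ\gamma$ with $T\to\infty$, these facts show that $\Pi(\gamma(T))$ accumulates only in $[a,e(\gamma)]$. Letting $a\to\xi_\gamma^+(t)$ and then $t\to\infty$ proves the first half of \eqref{eq:cluster}. If $x_k\to\theta$, the segments from $\gamma(0)$ to $x_k$ converge to $\gamma$. Applying \eqref{eq:flow} to their images and using (M2), we see that $\Pi(x_k)$ accumulates only in $[a,\xi^-_\gamma(t)]$. This proves the second half.

By \eqref{eq:cluster}, $C$ is an arc with initial point $e(\gamma)$. So $e(\gamma)$ depends only on $\theta$, and $\phi(\theta)=e(\gamma)$ is well defined. For a complete geodesic $\gamma$ from $\eta$ to $\theta$, travelled in both directions, we get
\[ \phi(\theta)\in[\xi_\gamma^+(t),\xi_\gamma^-(t))~,\qquad\phi(\eta)\in[\xi_\gamma^-(t),\xi_\gamma^+(t))~. \]
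So $\phi$ is injective and \eqref{eq:line} holds. The cyclic order of three disjoint proper half-lines in an oriented plane is a topological invariant. Applying this to $\Pi$ shows that $\phi$ preserves the cyclic order.

Finally, $C$ contains $\phi(\theta^\pm)$ by a diagonal argument, and $C\subset[\phi(\theta),\phi(\eta)]$ for all $\eta\neq\theta$. Since $\phi(\theta^-)\in(\phi(\eta),\phi(\theta)]$, it follows that $\phi(\theta^-)=\phi(\theta)$ and $C=C_\phi(\theta)$. Now \eqref{eq:ray} follows from \eqref{eq:cluster}.
\end{proof}

\subsection{Quasifuchsian AdS spacetimes}\label{ssec:qf}

We use the following facts from \cite{mess}, see also \cite[Sections 4 and 5]{BS20}. The universal cover of $M\in\QF$ embeds in $\AdS^3$ as a domain determined by the holonomy. A Cauchy surface of $M$ lifts to an embedding $\sigma:\widetilde S\to\AdS^3$ with
\begin{equation}\label{eq:equiv}
\sigma(gx)=\rho_L(g)\,\sigma(x)\,\rho_R(g)^{-1}~,\qquad g\in\pi_1S~.
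\end{equation}
Conversely, suppose that a proper spacelike embedding satisfies \eqref{eq:equiv} for two representations $\rho_L,\rho_R$. Then the quotient of its domain of dependence is a quasifuchsian AdS spacetime with holonomy $(\rho_L,\rho_R)$, containing $S$ as a Cauchy surface.

\begin{theorem}[{Tamburelli \cite[Proposition 7.1]{tam}, see also \cite{CS}}]\label{thm:tam}
Let $h$ be a smooth metric on $S$ with $K<-1$, and let $\rho_L$ be a Fuchsian representation. Then $(\widetilde S,\widetilde h)$ has a smooth past-convex isometric immersion satisfying \eqref{eq:equiv} for some $\rho_R$.
\end{theorem}

\begin{lemma}\label{lm:equiv}
Let $X$ be the universal cover of a locally $\CAT(-1)$ metric on $S$. If a past-convex isometric immersion $\sigma$ of $X$ satisfies \eqref{eq:equiv} with $\rho_L$ Fuchsian, then $\phi_\sigma$ is the $\rho_L$-equivariant homeomorphism $\phi_0:\partial X\to\partial\HH^2$.
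\end{lemma}

\begin{proof}
The map $\phi_\sigma\circ\phi_0^{-1}$ is strictly monotone and commutes with $\rho_L(\pi_1S)$. This group acts minimally on the circle, so the map has dense image and is a homeomorphism. It fixes the attracting point of every non-trivial element, so it is the identity.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

In this section $(X,d)$ is an oriented $\CAT(-1)$ plane and $\phi$ is an admissible map.

\subsection{Global rigidity}

The goal of this subsection is the following statement.

\begin{proposition}\label{prop:rigidity}
If $\sigma_1,\sigma_2$ are past-convex isometric immersions of $X$ with left boundary map $\phi$, then $\sigma_1^{-1}\sigma_2$ is constant.
\end{proposition}

Let $\Pi_1,\Pi_2$ be the maps of Lemma \ref{lm:Pi}. Both preserve orientation, by Proposition \ref{prop:boundary}. We use $\Pi_1:X\to\HH^2\cong\R^2$ as a global chart. Call a point \emph{regular} if each $\sigma_i$ is differentiable there and has a unique support plane, with future unit normal $n_i$. Almost every point is regular. At such a point we set
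\[ \xi_i=d\sigma_i\,\sigma_i^{-1}~,\qquad p_i=n_i\sigma_i^{-1}\in\HH^2~, \]
so that $\xi_i$ is an isomorphism from $\R^2$ to $p_i^\perp\subset\mathfrak g$.

Support planes vary continuously at a regular point $x$, so $d(x,x+tv)=|t|\,|\xi_i(v)|+o(t)$. Hence $I=\langle\xi_i\cdot,\xi_i\cdot\rangle$ does not depend on $i$. The formula $\xi_i(Jv)=p_i\xi_i(v)$ defines a rotation $J$ of angle $\pm\pi/2$ for $I$. It does not depend on $i$ either. Indeed, the isomorphisms $p^\perp\to T_q\HH^2$, $\xi\mapsto[\xi,q]$, form a connected family, and $\Pi_2\circ\Pi_1^{-1}$ preserves orientation. We order the coordinates of $\R^2$ so that $(v,Jv)$ is a positive basis. Note that
\begin{equation}\label{eq:clifford}
p_i\xi_i(v)=-\xi_i(v)p_i=\xi_i(Jv)~,\qquad\xi_i(u)\xi_i(v)=I(u,v)-I(Ju,v)\,p_i~.
\end{equation}
Since $G$ acts simply transitively on the unit tangent bundle of $\HH^2$, we can make the following definition.

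\begin{definition}
At a regular point, $N$ is the element of $G$ such that
\begin{equation}\label{eq:N}
Np_1N^{-1}=p_2~,\qquad N\xi_1(v)N^{-1}=-\xi_2(v)\quad\text{for all }v~.
\end{equation}
\end{definition}

We have to show that $N$ is the half-turn $p_1$. Let $\gamma$ be a geodesic starting or ending at a regular point $x$. It has a one-sided derivative $v$ there, because $\sigma_1\circ\gamma$ has one. The one-sided limit of $\xi_{i,\gamma}$ at $x$ is then $\xi_i(v)$ for both $i$, and
\begin{equation}\label{eq:arcs}
N(x)\,A(\xi_1(v))=A(-\xi_2(v))~.
\end{equation}
The hypothesis on the boundary maps enters through the next two lemmas.

\begin{lemma}\label{lm:elliptic}
On the regular points of a compact subset of $X$, the map $N$ takes values in a compact set of elliptic elements of $G$.
\end{lemma}

\begin{proof}
The $p_i$ are locally bounded, hence so is $N$. Suppose that $x_k\to x$, that $N(x_k)\to N_\infty$, and that $N_\infty$ fixes a point $\alpha\in\partial\HH^2$. Choose $\theta$ with $\alpha\in C_\phi(\theta)$. The rays from $x_k$ to $\theta$, with initial velocities $v_k$, converge to the ray $\gamma$ from $x$ to $\theta$. After extraction, $\xi_i(v_k)\to\zeta_i$. By (M1) and (M2), $A(\zeta_i)\supset A(\xi_{i,\gamma}(t))$ for $t>0$. So \eqref{eq:ray} gives
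\[ C_\phi(\theta)\subset A(\zeta_i)~,\qquad\phi(\theta)\neq\zeta_i^-\qquad(i=1,2)~. \]
By \eqref{eq:arcs}, $\alpha$ lies in $A(-\zeta_2)$ as well as in $A(\zeta_2)$, so it is one of the points $\zeta_2^\pm=N_\infty\zeta_1^\mp$. Thus $\alpha=\zeta_i^+=\zeta_j^-$ with $\{i,j\}=\{1,2\}$. The subarc $C_\phi(\theta)$ of $A(\zeta_i)$ then contains $\zeta_i^+$, which must be its initial point $\phi(\theta)$. So $\phi(\theta)=\zeta_j^-$, a contradiction.
\end{proof}

The projection $\SL(2,\R)\to G$ restricts to a diffeomorphism from
\[ \cE=\{\cos t+(\sin t)\,q~:~0<t<\pi,\ q\in\HH^2\} \]
onto the set of elliptic elements. From now on we consider $N$ as a map to $\cE$.

\begin{lemma}\label{lm:infinity}
If regular points $x_k$ converge to $\theta\in\partial X$ and $N(x_k)$ converges to $N_\infty\in\SL(2,\R)$, then $N_\infty\in\HH^2$.
\end{lemma}

\begin{proof}
Write $C=C_\phi(\theta)$, and let $C'$ be the closure of its complement. Applying \eqref{eq:ray} and \eqref{eq:arcs} to the ray from $x_k$ to $\theta$ gives $N(x_k)C\subset C'$. Hence $N_\infty C\subset C'$.

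Next let $\gamma$ be a complete geodesic from some $\eta$ to $\theta$, and let $\gamma_k$ be the segment from $\gamma(0)$ to $x_k$. Fix $t>0$. By (M1) and \eqref{eq:arcs} at the end of $\gamma_k$, the map $N(x_k)$ sends the complement of $A(\xi_{1,\gamma_k}(t))$ into $A(\xi_{2,\gamma_k}(t))$. Let $k\to\infty$, using (M2), and then $t\to\infty$, using \eqref{eq:line}. We find that $N_\infty$ sends the complement of $[\phi(\theta),\phi(\eta)]$ into $[\phi(\theta),\phi(\eta)]$. Letting $\eta$ decrease to $\theta$ gives $N_\infty C'\subset C$.

So $C$ is not a point, and $N_\infty$ exchanges the arcs $C$ and $C'$. It therefore exchanges their endpoints, and has trace zero. The traceless elements of the closure of $\cE$ are the points of $\HH^2$.
\end{proof}

We now need to differentiate $N$. We use functions of bounded variation, for which our reference is \cite{AFP}.

\begin{lemma}\label{lm:BV}
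The maps $p_i$, $\xi_i$ and $N$ are locally bounded and belong to $\BV$.
\end{lemma}

\begin{proof}
Gradients of concave functions are in $\BV$, and this class is invariant under bi-Lipschitz changes of variables \cite[Theorem 3.16]{AFP}. So $p_i\in\BV$. In the chart $\Pi_i$, the form $\xi_i$ is the inverse of the map $\xi\mapsto[\xi,\Pi_i]$ restricted to $p_i^\perp$, so it is in $\BV$. In view of Lemma \ref{lm:elliptic}, it remains to show that $D\Psi\in\BV$, where $\Psi=\Pi_2\circ\Pi_1^{-1}$.

Let $T_i$ be the positive square root of the matrix of $I$ in the chart $\Pi_i$, considered as a function in the chart $\Pi_1$. Then $T_i^{\pm1}$ is locally bounded, $T_i\in\BV$, and $T_2\,D\Psi\,T_1^{-1}\in\SO(2)$ almost everywhere. Work in a bounded region, and put $\nu=|DT_1|+|DT_2|$. Let $Q$ be a square of side $r$, and let $\overline T_i$ be the mean of $T_i$ on $Q$. The Sobolev--Poincar\'e inequality gives
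\[ \big\|\dist(\overline T_2\,D\Psi\,\overline T_1^{-1},\SO(2))\big\|_{L^2(Q)}\leq c\,\nu(Q)~. \]
The rigidity estimate of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM} states that
\[ \min_{R\in\SO(2)}\|Du-R\|_{L^2}\leq c\,\|\dist(Du,\SO(2))\|_{L^2} \]
for maps $u\in W^{1,2}$ on a bounded Lipschitz domain. The constant is scale invariant, and uniform over uniformly bi-Lipschitz equivalent domains. Apply it to $\overline T_2\circ\Psi\circ\overline T_1^{-1}$ on $\overline T_1Q$, and use the Cauchy--Schwarz inequality. We obtain a constant matrix $M_Q$ with $\|D\Psi-M_Q\|_{L^1(Q)}\leq c'r\,\nu(Q)$. Summing over a grid of overlapping squares with $r=4|h|$ gives $\|D\Psi(\cdot+h)-D\Psi\|_{L^1}=O(|h|)$ on compact sets. So $D\Psi\in\BV$.
\end{proof}

Let $U=(\sigma_i,p_i,\xi_i)_{i=1,2}$. Its derivative is the sum of a \emph{diffuse part} $\widetilde DU$ and a \emph{jump part}. The diffuse part vanishes on sets of $\sigma$-finite length, and $U$ has an approximate limit outside such a set. The jump part is carried by a rectifiable set, along which $U$ has two distinct one-sided approximate limits $U_\pm$. If $F$ is of class $C^1$, the diffuse derivative of $F(U)$ is $dF(U)\widetilde DU$, and its jump is $F(U_+)-F(U_-)$ \cite[Theorem 3.96]{AFP}. Approximate and one-sided limits are limits of values at regular points, so they satisfy \eqref{eq:support}, \eqref{eq:clifford} and \eqref{eq:N}.

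Let $\lambda$ be the sum of $|\widetilde DU|$ and the Lebesgue measure, and let $w\geq0$ be the density of the Lebesgue measure with respect to $\lambda$. For a function $f$ of $U$, we write $\delta_uf$ for the density with respect to $\lambda$ of its diffuse derivative in the direction $u$. Thus $\delta$ obeys the Leibniz and chain rules, and $\delta\sigma_i=w\,d\sigma_i$. For a $1$-form $\alpha$ we put $\delta\alpha(u,v)=(\delta_u\alpha)(v)-(\delta_v\alpha)(u)$. For smooth surfaces one may simply take $w=1$ and $\delta=d$ below.

\begin{lemma}\label{lm:structure}
There are $I$-self-adjoint operators $B_1,B_2\geq0$, defined $\lambda$-almost everywhere, such that for every vector $u$ and every unit vector $e$,
\begin{equation}\label{eq:structure}
\delta_up_i=-\xi_i\big((B_i+wJ)u\big)~,\qquad\delta\xi_i(e,Je)=-2w\,p_i~.
\end{equation}
Moreover, with $B=\frac12(B_1+B_2)$ and $T=B+wJ$,
\begin{equation}\label{eq:dN}
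\delta_uN=N\,\xi_1(JTu)~.
\end{equation}
\end{lemma}

\begin{proof}
The vector $\delta_un_i$ is orthogonal to $n_i$ and $\sigma_i$, so we can define $B_i$ by $\delta_un_i=-d\sigma_i(B_iu)$. Differentiating $\langle n_i,\partial_v\sigma_i\rangle=0$ gives $I(B_iu,v)=\langle n_i,\delta_u\partial_v\sigma_i\rangle$, which is symmetric in $u$ and $v$.

By \eqref{eq:support}, $\langle n_i(x)-n_i(y),\sigma_i(x)-\sigma_i(y)\rangle\leq0$ for nearby points $x,y$. Fix a direction $v$. On almost every line parallel to $v$, the maps $n_i$ and $\partial_v\sigma_i$ have locally bounded variation. Let $x,y$ be the ends of intervals of this line shrinking to a point of continuity of both maps. By differentiation of measures, $\langle\widetilde Dn_i,\partial_v\sigma_i\rangle$ is a non-positive measure on the line. Integrating over the lines \cite[Theorem 3.108]{AFP} gives $I(B_iv,v)\geq0$. Using countably many directions, we get $B_i\geq0$.

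The Leibniz rule gives $\delta_up_i=-\xi_i(B_iu)-w\,p_i\xi_i(u)$ and $\delta\xi_i(u,v)=w[\xi_i(u),\xi_i(v)]$. With \eqref{eq:clifford}, this proves \eqref{eq:structure}.

Write $Z_u=N^{-1}\delta_uN=\xi_1(z_u)+\tau_up_1$. Differentiating the first equation in \eqref{eq:N} gives $[Z_u,p_1]=2\xi_1(Tu)$. Since $[Z_u,p_1]=-2\xi_1(Jz_u)$, we get $z_u=JTu$. The second equation gives
\[ -N^{-1}\delta\xi_2(e,Je)N=[Z_e,\xi_1(Je)]-[Z_{Je},\xi_1(e)]+\delta\xi_1(e,Je)~. \]
Its component in $p_1^\perp$ reads $0=-2\tau_e\xi_1(e)-2\tau_{Je}\xi_1(Je)$. So $\tau=0$.
\end{proof}

The next lemma is the central step of the proof.

\begin{lemma}\label{lm:max}
Let $L$ be a linear form on $M_2(\R)$. If $L(N)\leq0$ almost everywhere outside a compact subset of $X$, then $L(N)\leq0$ almost everywhere.
\end{lemma}

\begin{proof}
Define a function $\mu$, a $1$-form $\beta$ and a vector field $V$ by
\[ \mu=L(N)~,\qquad\beta(v)=L(N\xi_1(v))=I(V,v)~. \]
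Let $\chi(s)=\max(s,0)^2$. The form $\alpha=\chi(\mu)\beta$ has bounded variation and compact support, so the measure $d\alpha$ has total mass zero. We will show that this measure is non-negative.

\emph{The diffuse part.} By \eqref{eq:dN},
\begin{equation}\label{eq:dmu}
\delta_u\mu=\beta(JTu)~.
\end{equation}
Since $\beta(Je)e-\beta(e)Je=-JV$, it follows that
\[ (\delta\mu\wedge\beta)(e,Je)=-I(V,JTJV)=I(BJV,JV)~. \]
By \eqref{eq:clifford}, $\xi_1(JTe)\xi_1(Je)-\xi_1(JTJe)\xi_1(e)=\tr B+2wp_1$. Together with \eqref{eq:structure} and \eqref{eq:dN}, this gives $\delta\beta(e,Je)=\mu\tr B$. Therefore
\begin{equation}\label{eq:diffuse}
\delta\alpha(e,Je)=\chi'(\mu)\,I(BJV,JV)+\chi(\mu)\,\mu\,\tr B\ \geq\ 0~.
\end{equation}

\emph{The jump part.} At a jump point of $U$, let $e$ be tangent to the jump set, and let $+$ denote the side to the left of $e$. The rescalings of $\sigma_i$ at this point converge to a continuous map whose differentials on the two half-planes are the one-sided limits of $d\sigma_i$. So $\xi_i(e)$ has the same limit $\zeta_i$ on both sides. Normalize $e$ so that $\zeta_1$ and $\zeta_2$ are unit vectors. Both $p_{i,+}$ and $p_{i,-}$ are orthogonal to $\zeta_i$, so
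\[ p_{i,+}=p_{i,-}\exp(-a_i\zeta_i) \]
for some $a_i\in\R$. The vector $J_+e$ points to the $+$ side, so \eqref{eq:support} gives
\[ 0\leq\langle p_{i,-},\xi_{i,+}(J_+e)\rangle=\langle p_{i,-},p_{i,+}\zeta_i\rangle=\sinh a_i~. \]

Put $a=(a_1+a_2)/2\geq0$. The element $N_-\exp(-a\zeta_1)$ conjugates $\zeta_1$ to $-\zeta_2$, and it conjugates $p_{1,+}$ to
\[ N_-\,p_{1,-}\exp\big((2a-a_1)\zeta_1\big)N_-^{-1}=p_{2,-}\exp(-a_2\zeta_2)=p_{2,+}~. \]
So it equals $\pm N_+$. Writing $N_\pm=\cos t_\pm+(\sin t_\pm)q_\pm\in\cE$, we have
\[ \tfrac12\tr(N_-^{-1}N_+)=\cos t_-\cos t_+-\sin t_-\sin t_+\langle q_-,q_+\rangle\geq\cos(t_+-t_-)>-1~. \]
This excludes the minus sign, so $N_+=N_-\exp(-a\zeta_1)$. Moreover $a>0$. Otherwise $p_1,p_2,N$ would not jump, and neither would $\xi_1$, which is determined by $\sigma_1$ and $p_1$, nor $\xi_2$.

The function $m(s)=L(N_-\exp(-s\zeta_1))$ satisfies $m''=m$. The limits of $(\mu,\beta(e))$ on the $-$ and $+$ sides are the values of $(m,-m')$ at $0$ and at $a$. So the density of $d\alpha$ along the jump set is a positive multiple of
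\begin{equation}\label{eq:jump}
\alpha_-(e)-\alpha_+(e)=\big[\chi(m)m'\big]_0^a=\int_0^a\big(\chi'(m)\,m'^2+\chi(m)\,m\big)\,ds\ \geq\ 0~.
\end{equation}

\emph{Conclusion.} Since $d\alpha$ has total mass zero, both \eqref{eq:diffuse} and \eqref{eq:jump} vanish. Hence $B_1=B_2=0$ holds $\lambda$-almost everywhere on $\{\mu>0\}$, and $\mu_\pm\leq0$ at almost every point of the jump set.

Now consider $\beta'(v)=\beta(Jv)=L(Np_1\xi_1(v))$ and $\alpha'=\chi(\mu)\beta'$. The form $\alpha'$ has compact support, and its derivative has no jump part. On $\{\mu>0\}$, Lemma \ref{lm:structure} gives $\delta(Np_1)=0$ and $\delta\mu=-w\beta$, hence also $\delta\beta'(e,Je)=2w\mu$. Therefore
\[ 0=\int_Xd\alpha'=\int_X\big(\chi'(\mu)\,I(V,V)+2\chi(\mu)\,\mu\big)\,d\mathrm{area}_I~, \]
and $\mu\leq0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigidity}]
Fix $\varepsilon>0$ and a sign, and let $L(g)=\pm\frac12\tr g+\frac\varepsilon2\tr(og)$. On $\cE$,
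\[ L(\cos t+(\sin t)q)=\pm\cos t-\varepsilon\sin t\,\cosh d_{\HH^2}(o,q)~. \]
So $\cE\cap\{L>0\}$ is bounded in $M_2(\R)$, and $L\leq-\varepsilon$ on $\HH^2$. By Lemma \ref{lm:infinity}, the regular points where $L(N)>0$ cannot accumulate on $\partial X$. Lemma \ref{lm:max} then shows that $L(N)\leq0$ almost everywhere. Letting $\varepsilon\to0$, for both signs, gives $\tr N=0$.

Now use \eqref{eq:dmu} with $L=\tr$. At Lebesgue-almost every point $w>0$, so $\det T=\det B+w^2>0$, and therefore $\tr(N\xi_1(v))=0$ for all $v$. Thus $N\in\HH^2$ is orthogonal to $p_1^\perp$, that is, $N=p_1$. By \eqref{eq:clifford} and \eqref{eq:N}, $\xi_1=\xi_2$ almost everywhere. The locally Lipschitz map $\sigma_1^{-1}\sigma_2$ has differential $\sigma_1^{-1}(\xi_2-\xi_1)\sigma_2=0$, so it is constant.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:existence}
There is a past-convex isometric immersion of $X$ with left boundary map $\phi$.
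\end{proposition}

We first approximate $(X,\phi)$ by data coming from closed surfaces.

\begin{lemma}\label{lm:approx}
There are closed disks $P_k\subset X$, smooth $\CAT(-1)$ planes $(X_k,d_k)$ containing $P_k$ as a topological subspace, and smooth past-convex isometric immersions $\sigma_k$ of $X_k$, with left boundary maps $\phi_k$, such that the following holds.
\begin{enumerate}[(1)]
\item Each compact subset of $X$ lies in $P_k$ for large $k$, and $|d_k-d|\leq2/k$ on $P_k\times P_k$.
\item Let $\gamma_k$ be rays in $X_k$ whose origins stay in a compact subset of $X$. After extraction, $\gamma_k$ converges to a ray $\gamma$ of $X$, and $\phi_k(\gamma_k(\infty))$ converges to a point of $C_\phi(\gamma(\infty))$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Two polygons.} Fix a metric on the closed disk $\overline X$. By Theorem \ref{thm:smooth}, there is a smooth metric on $X$ with $K\leq-1$ whose distance $d'$ satisfies $|d'-d|\leq1/k$. It is complete and has the same compactification as $d$. Choose cyclically ordered points $\theta_1,\dots,\theta_n\in\partial X$. Let $P_k$ be the $d'$-geodesic polygon whose vertices are the points where the rays from a base point to the $\theta_j$ meet a large circle about that point. It is convex, with positive angles. Taking the $\theta_j$ dense enough and then the circle large enough, we can assume that the union of the $j$-th side $s_j$ and of $[\theta_j,\theta_{j+1}]$ has diameter at most $1/k$ in $\overline X$. Each compact subset of $X$ then lies in $P_k$ for large $k$.

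Let $u_j$ be the unit spacelike vectors with $A(u_j)=[\phi(\theta_j),\phi(\theta_{j+1})]$. They are normal to the sides of an ideal polygon, and $\langle u_j,u_{j+1}\rangle=-1$. Moving one endpoint of one side changes exactly one of these products to first order. So, by the implicit function theorem, for large $m$ we can perturb the $u_j$ to make all the products equal to $-\cos(\pi/m)$. We obtain a compact convex polygon $Q\subset\HH^2$ with all angles $\pi/m$. We choose $m$ so large that the line through its $j$-th side cuts off an arc within $1/k$ of $[\phi(\theta_j),\phi(\theta_{j+1})]$, and that all angles of $P_k$ are at least $\pi/m$.

\emph{A closed surface.} The reflections in the sides of $Q$ generate a group $W$ and a tiling of $\HH^2$. Replace each tile by a copy of $(P_k,d')$. This gives a length space $(Y,d_Y)$, with an isometric action of $W$ and an equivariant homeomorphism to $\HH^2$. By Reshetnyak's gluing theorem, $Y$ is locally $\CAT(-1)$. At a vertex, one glues two unions of $m$ consecutive sectors, each of which has geodesic boundary because its angle is at least $\pi$. So $Y$ is a $\CAT(-1)$ plane. The folding map $Y\to P_k$ is $1$-Lipschitz, so $d_Y=d'$ on $P_k$.

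Let $\Gamma\subset W\cap G$ be a torsion-free subgroup of finite index. By Theorem \ref{thm:smooth} and a slight rescaling, the metric of the closed surface $Y/\Gamma$ is a uniform limit of smooth metrics with $K<-1$. Cutting shortest paths into short pieces, we see that for any $\epsilon>0$ one of these metrics lifts to a distance $d_k$ on $Y$ with $|d_k-d_Y|\leq\epsilon(1+d_Y)$. Take $\epsilon\leq1/2$ so small that $|d_k-d_Y|\leq1/k$ on $P_k$, and let $X_k=(Y,d_k)$. Then (1) holds. Theorem \ref{thm:tam}, with $\rho_L$ the inclusion $\Gamma\subset G$, provides $\sigma_k$. By Lemma \ref{lm:equiv}, $\phi_k$ is the boundary extension of the homeomorphism $Y\to\HH^2$.

\emph{Proof of (2).} By (1), the rays $\gamma_k$ stay in $P_k$ for a time tending to infinity, and a subsequence converges to a ray $\gamma$ of $X$. Let $\theta=\gamma(\infty)$. Let $\gamma_k^*$ be the $d_Y$-ray with the same origin and endpoint as $\gamma_k$. By the Morse lemma, it is at uniformly bounded distance from $\gamma_k$. Hence its last point $z_k$ in $P_k$ converges to $\theta$ in $\overline X$.

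At $z_k$, the ray $\gamma_k^*$ crosses the fixed line of the reflection in some side $s_j$ containing $z_k$. This line is convex in $Y$, so the ray never returns to it. Therefore $\phi_k(\gamma_k(\infty))$ is within $1/k$ of $[\phi(\theta_j),\phi(\theta_{j+1})]$. The arcs $[\theta_j,\theta_{j+1}]$ so obtained converge to $\theta$. So all limit points lie in $[\phi(\theta^-),\phi(\theta^+)]=C_\phi(\theta)$.
\end{proof}

Let $n_k$ be the future unit normal of $\sigma_k$. We now write $\xi_k=d\sigma_k\,\sigma_k^{-1}$ and $p_k=n_k\sigma_k^{-1}$.

\begin{lemma}\label{lm:bound}
The maps $p_k$ are uniformly bounded on each compact subset of $X$.
\end{lemma}

\begin{proof}
Suppose that $x_k$ stays in a compact set and that $q_k=p_k(x_k)\to\alpha\in\partial\HH^2$. As $v$ runs over the unit vectors at $x_k$, the arcs $A(\xi_k(v))$ run over the ideal boundaries of the half-planes whose boundary line contains $q_k$. Two of these half-planes do not contain $o$ and have boundary at angle $\pi/4$ with the segment $[o,q_k]$. They correspond to orthogonal vectors $v_k,v_k'$, and both arcs shrink to $\alpha$.

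Let $\gamma_k,\gamma_k'$ be the rays with initial velocities $v_k,v_k'$. By \eqref{eq:ray}, the images of their endpoints under $\phi_k$ tend to $\alpha$. By comparison, $d_k(\gamma_k(t),\gamma_k'(t))\geq\sqrt2\,t$, so their limit rays have distinct endpoints $\theta,\theta'$. Lemma \ref{lm:approx} gives $\alpha\in C_\phi(\theta)\cap C_\phi(\theta')$, but this set is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
Fix $x_0\in X$, and multiply $\sigma_k$ on the right so that $\sigma_k(x_0)=1$. This changes neither $\xi_k$, $p_k$ nor $\phi_k$. By Lemma \ref{lm:bound}, the $\sigma_k$ are uniformly Lipschitz on $d_k$-balls of fixed radius about $x_0$. So a subsequence converges locally uniformly to a map $\sigma:X\to G$. The inequality of Lemma \ref{lm:Pi} passes to the limit, so $\sigma$ is injective.

Let $x\in X$, and choose an affine box centered at $\sigma(x)$. By Lemmas \ref{lm:Pi} and \ref{lm:bound}, the surfaces $\sigma_k(X_k)$ are properly embedded, and their tangent planes near $\sigma(x)$ stay in a compact set of spacelike planes. So the sheet through $\sigma_k(x)$ contains the graph of a smooth concave function $f_k$ over a fixed disk, with uniformly bounded slope. After extraction, $f_k\to f$. Every support plane of the graph of $f$ is a limit of tangent planes of the graphs of the $f_k$, so this graph is a patch. The map $\sigma$ sends a neighbourhood of $x$ injectively into the patch, hence onto an open subset. It is a local isometry by Lemma \ref{lm:liberman} and Lemma \ref{lm:approx}(1). So $\sigma$ is a past-convex isometric immersion.

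It remains to identify $\phi_\sigma$. Let $\theta$ be a point where both $\phi$ and $\phi_\sigma$ are continuous, and let $\gamma$ be a complete geodesic from some $\eta$ to $\theta$. If $t_k\to\infty$ slowly enough, the $d_k$-rays $\gamma_k$ from $\gamma(0)$ through $\gamma(t_k)$ converge to $\gamma|_{[0,\infty)}$. Apply \eqref{eq:ray} to $\sigma_k$ and $\gamma_k$, and pass to the limit using (M2) and Lemma \ref{lm:approx}(2). This gives $\phi(\theta)\in A(\xi_\gamma(t))$ for $t>0$. By \eqref{eq:line}, $\phi(\theta)\in[\phi_\sigma(\theta),\phi_\sigma(\eta)]$. Since $\eta$ is arbitrary, \eqref{eq:C} gives $\phi(\theta)=\phi_\sigma(\theta)$.

Thus $\phi$ and $\phi_\sigma$ agree off a countable set. They are therefore admissible for the same orientation, and they agree everywhere by one-sided continuity.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:closed} and \ref{thm:plane}}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
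Part (1) is contained in Lemma \ref{lm:Pi} and Proposition \ref{prop:boundary}. Part (2) follows from Propositions \ref{prop:rigidity} and \ref{prop:existence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $X$ be the universal cover of $(S,d)$, let $\rho_L$ be a holonomy representation of $h_0$, and let $\phi:\partial X\to\partial\HH^2$ be the $\rho_L$-equivariant homeomorphism. Theorem \ref{thm:plane} gives an embedding $\sigma$ with $\phi_\sigma=\phi$. For $g\in\pi_1S$, the immersion $x\mapsto\rho_L(g)^{-1}\sigma(gx)$ also has left boundary map $\phi$. So it equals $\sigma\rho_R(g)^{-1}$ for a unique $\rho_R(g)\in G$. Then $\rho_R$ is a representation and \eqref{eq:equiv} holds. By Section \ref{ssec:qf}, $\sigma$ descends to the required embedding in a spacetime with left metric $h_0$.

Conversely, any such embedding lifts to an immersion $\sigma'$ of $X$ which is equivariant for a pair $(\rho_L,\rho_R')$, after a left translation. By Lemma \ref{lm:equiv}, $\phi_{\sigma'}=\phi$. So $\sigma'=\sigma b$ for some $b\in G$, and $\rho_R'=b^{-1}\rho_Rb$. Right multiplication by $b$ induces an isometry between the two marked spacetimes, and this isometry carries one embedding to the other.
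\end{proof}

\section{Applications}\label{sec:appl}

A hyperbolic cone-metric with angles larger than $2\pi$ is locally $\CAT(-1)$. Prosanov \cite{pro} realizes it, for each left metric, on a future-convex \emph{bent} Cauchy surface, that is, a polyhedral surface which may also be pleated along a lamination. The future-convex form of Theorem \ref{thm:closed} removes the smallness assumption from his uniqueness statement.

\begin{corollary}
For every hyperbolic cone-metric on $S$ with angles larger than $2\pi$, and every left metric, the future-convex bent realization is unique. Every convex Cauchy surface carrying such a metric is bent.
\end{corollary}

Comparing Theorem \ref{thm:closed} with Theorem \ref{thm:tam} in the same way gives a regularity statement.

\begin{corollary}
If the metric induced on a convex Cauchy surface in a quasifuchsian AdS spacetime is isometric to a smooth metric with $K<-1$, then the surface is smooth.
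\end{corollary}

Finally, the construction of $\rho_R$ in the proof of Theorem \ref{thm:closed} does not use compactness. It therefore applies to orbifolds, to surfaces with cusps or funnels, and to surfaces of infinite type.

\begin{corollary}
Let a group $\Gamma$ act by isometries on an oriented $\CAT(-1)$ plane $X$. Let $\rho_L:\Gamma\to G$ be a representation, and let $\phi$ be a $\rho_L$-equivariant admissible map. Then there are a representation $\rho_R:\Gamma\to G$ and a $(\rho_L,\rho_R)$-equivariant past-convex isometric embedding $\sigma:X\to\AdS^3$ with $\phi_\sigma=\phi$. The pair $(\sigma,\rho_R)$ is unique up to replacing it by $(\sigma b,b^{-1}\rho_Rb)$ with $b\in G$.
\end{corollary}

\end{document}
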